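\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\optord}{\mathrm{OPT}_{\mathrm{ord}}}

\title{Stochastic Load Balancing on Unrelated Machines:\\ Beyond the Adaptivity Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In stochastic load balancing, jobs with independent random sizes are assigned to $m$ unrelated machines, and the size of a job is seen only after it is assigned. The goal is to minimize the expected makespan. The best known polynomial-time guarantee against the optimal \emph{adaptive} policy is $O(\log m/\log\log m)$. It is attained by a non-adaptive assignment, and no non-adaptive assignment can do better. Can an efficient policy use adaptivity to pass this barrier?

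\smallskip
We show that it can. We give a polynomial-time policy that approximates the optimal adaptive policy within a factor of $O(\log\log m)$, for arbitrary explicitly given size distributions. We also show that if the order of the jobs is prescribed, then the optimal policy for that order is NP-hard to approximate within any constant.
\end{abstract}

\section{Introduction}

A scheduler who does not know how large its jobs are has one evident defence: it can watch the loads as they build up, and steer the remaining work away from the machines that were unlucky. The theory of stochastic optimization has mostly avoided analyzing such behavior. Its standard method is to find a good non-adaptive solution and to prove that adaptivity would not have helped much. The method can take us no further than the \emph{adaptivity gap}, the worst ratio between the best non-adaptive and the best adaptive solution.

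We study a basic problem for which this gap is large. There are $n$ jobs and $m$ machines. Job $j$ has a random size $X_{ij}\ge0$ on machine $i$. The distributions are known, and different jobs are independent. An \emph{adaptive policy} repeatedly selects an unassigned job, irrevocably assigns it to a machine, and then observes its size there. The load of a machine is the total size of its jobs, and the makespan is the largest load. We write $\opt$ for the least expected makespan of any adaptive policy, with no limit on computation.

For deterministic sizes this is makespan minimization on unrelated machines, which has a $2$-approximation \cite{LST}. For random sizes, Gupta, Kumar, Nagarajan and Shen \cite{GKNS} approximate the best \emph{non-adaptive} assignment within a constant. They also show that the adaptivity gap is $\Omega(\log m/\log\log m)$, even on identical machines. Eberle, Gupta, Megow, Moseley and Zhou \cite{EGMMZ} match this bound with a non-adaptive $O(\log m/\log\log m)$-approximation of $\opt$, and they use adaptivity to obtain a constant on \emph{related} machines. This left open whether an efficient policy can beat the adaptivity gap on unrelated machines. To our knowledge, no $o(\log m/\log\log m)$-approximation was known.

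Our main result answers this question, and improves the ratio exponentially.

\begin{theorem}\label{thm:alg}
Stochastic load balancing on unrelated machines has a randomized polynomial-time adaptive policy with expected makespan $O(\log\log m)\cdot\opt$.
\end{theorem}

Our approach comes from the work of Papadimitriou, Pollner, Saberi and Wajc \cite{PPSW} on online stochastic matching. They pass a different barrier, the prophet inequality, by using the fact that an online algorithm's past is independent of the next random event. This fact gives a linear program (LP) that bounds the optimal policy. They round the LP with an algorithm that grants a second chance when the first fails. We use the same independence to justify a \emph{random} LP, in which each machine has its own degree of risk aversion.

The policy of Theorem~\ref{thm:alg} chooses the order of the jobs, as does its benchmark. In the model of \cite{PPSW} the order is fixed and known. Let $\optord$ be the least expected makespan of an adaptive policy that must assign the jobs in a given order. For this variant we rule out a constant factor.

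\begin{theorem}\label{thm:hard}
For every constant $\alpha$, it is NP-hard to approximate $\optord$ within a factor of $\alpha$.
\end{theorem}

The two theorems concern different benchmarks. We do not determine whether $\opt$ itself can be approximated within a constant.

\subsection{Techniques}

\subsubsection{Hardness}
In the reduction of \cite{PPSW}, the occupied bins record a truth assignment, and rare arrivals test whether a clause still has a free bin. We stack many such tests, each far rarer than the one before. A policy that knows a hidden coloring gives each test its own machines. If no such coloring exists, the tests pile up on some machine.

\subsubsection{Algorithm}

\paragraph{\underline{A Random LP Benchmark.}}
An LP that constrains only expected loads cannot tell whether an unlucky machine has anywhere to send its jobs. We give each machine a \emph{level} $\theta$, and measure its jobs by their effective size $\frac1\theta\log\EE[2^{\theta X}]$, which grows with $\theta$. An adaptive policy need not satisfy such constraints when all the levels are high. We show that the LP is nevertheless likely to be feasible when the levels are independent and have exponential tails. The reason is that the true behavior of a machine is a mixture, with a small component in which its sizes are biased upwards. The optimal policy must cope with a typical draw from this mixture.

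\paragraph{\underline{Raising Levels.}}
Our policy works in rounds. When a machine's load runs well ahead of the effective size it has received, we \emph{flag} it, double its level, and solve the LP again. A machine passes through $O(\log\log m)$ levels. Flags are rare enough for the levels to have the required tails. We add artificial flags so that each machine is flagged with an exactly prescribed probability. The sequence of LP solutions is then independent of the random choices that decide which jobs are attempted.

\paragraph{\underline{Two Chances.}}
The LP solution may change completely between rounds, so no machine can afford to follow every solution in full. Each job therefore first tries a random round. A large job may be rejected because its machine has received too many others. The rejected jobs form groups of polylogarithmic size, and a deterministic second chance clears each group in $O(\log\log m)$ passes.

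\subsection{Related Work}

Kleinberg, Rabani and Tardos \cite{KRT} gave a constant approximation of the best non-adaptive assignment on identical machines. They used effective sizes, a notion from queueing theory \cite{Kelly}, and treated very large sizes separately. Effective sizes with machine-dependent parameters appear in \cite{GKNS}, where the parameters are derived from an LP solution. See \cite{IS} for other norms of the load vector. All these results compare with non-adaptive solutions. The device of stopping the optimal adaptive policy at a load threshold is from \cite{EGMMZ}.

Several other ingredients have precedents. Doubly exponential decay of the fraction of overloaded machines underlies balanced allocations \cite{ABKU}, and also the policies of \cite{SS} for identical machines. Adjusting a probability to an exact value is common in online rounding \cite{EFGT,PPSW}. The argument that rejected jobs form small components is that of Beck \cite{Beck} and Alon \cite{Alon}. It was used to round fractional schedules online, with known job sizes, in \cite{LLMV,LX}. Our count of the jobs served in a pass resembles the analysis of greedy assignment in \cite{ANR}. What is new here is the validity of the random LP against adaptive policies (Lemma~\ref{lem:lp}), and a policy whose levels have the distribution this lemma requires.

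LP bounds on adaptive policies based on independence also appear in \cite{DGV,TT}. For later work on approximating the optimal online matching policy, see \cite{BDPSW,TY}. A separate literature studies stochastic scheduling in real time, where sizes are learned as jobs run; see \cite{MPUZ} for recent hardness results in that model.

\section{Preliminaries}\label{sec:prelims}

Logarithms are to base $2$. Each $X_{ij}$ is given by a finite list of rational values and probabilities. Policies may toss coins of rational bias.

\paragraph{\underline{Independence.}}
A policy chooses a machine for a job before it sees the job's size. This has the following consequence, which we use throughout.

\begin{observation}\label{obs:indep}
Condition on the history of a policy and on its decision to assign $j$ to $i$ next. Then $X_{ij}$ has its prior distribution. In particular, if $I_{ij}$ indicates that $j$ is assigned to $i$, then $\EE[I_{ij}f(X_{ij})]=\EE[I_{ij}]\cdot\EE[f(X_{ij})]$ for every function $f$.
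\end{observation}

Let $\mu_j:=\min_i\EE[X_{ij}]$ and $\mu:=\sum_j\mu_j$. To assign $j$ \emph{cheaply} is to put it on a machine attaining $\mu_j$. Every policy has expected total load at least $\mu$, with equality for the cheap assignment. Hence
\begin{equation}\label{eq:mu}
\mu/m\le\opt\le\mu.
\end{equation}
Deleting jobs cannot increase $\opt$, since a policy can simulate the missing jobs.

\paragraph{\underline{Effective Sizes.}}
For a random variable $Y\in[0,1]$ and $\theta\ge1$, let
\[
\beta_\theta(Y):=\frac1\theta\log\EE\big[2^{\theta Y}\big]\in[0,1].
\]
By Jensen's inequality this is non-decreasing in $\theta$. Since $2^y\le1+y$ on $[0,1]$, we have $\beta_1(Y)\le\frac32\EE[Y]$. So if $V$ is a sum of independent $[0,1]$-valued variables, then
\begin{equation}\label{eq:mgf}
\EE\big[2^V\big]\le 2^{\frac32\EE[V]}.
\end{equation}

\paragraph{\underline{Rounding Assignments.}}

\begin{lemma}[Shmoys and Tardos \cite{ST}]\label{lem:st}
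Let $b_{ij}\in[0,1]$ and $z_{ij}\ge0$, and let $x\ge0$ satisfy $\sum_ix_{ij}=1$ for all $j$. In deterministic polynomial time one can find an assignment $\sigma$ of jobs to machines with
\[
\sum_{j:\sigma(j)=i}b_{ij}\le1+\sum_jb_{ij}x_{ij}\ \text{ for all }i,
\qquad
\sum_jz_{\sigma(j),j}\le\sum_{i,j}z_{ij}x_{ij}.
\]
\end{lemma}

\paragraph{\underline{Rainbow Colorings.}}
A $K$-coloring of the vertices of a hypergraph is \emph{rainbow} if every edge contains all $K$ colors.

\begin{lemma}[Guruswami and Lee \cite{GL}]\label{lem:gl}
For every $K\ge2$ there is a $d$ for which it is NP-hard to distinguish $d$-uniform hypergraphs that have a rainbow $K$-coloring from those in which every $K$-coloring has a monochromatic edge.
\end{lemma}

\section{NP-Hardness for a Prescribed Order}\label{sec:hard}

This section proves Theorem~\ref{thm:hard}.

\paragraph{The reduction.}
Let $(V,E)$ be a $d$-uniform hypergraph as in Lemma~\ref{lem:gl}. Set $\gamma_1:=1$, and for $s=1,\dots,K$ set
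\[
\lambda_s:=\frac{\gamma_s^d}{2K^2|E|},\qquad
\gamma_{s+1}:=\frac{\lambda_s\gamma_s^d}{4dK|E|}.
\]
Let $N:=\lceil4d|E|/\gamma_{K+1}\rceil$. Each vertex $v$ has a \emph{cloud} of machines $(v,1),\dots,(v,N)$. There is also one \emph{spare} machine.

The jobs come in stages $s=1,\dots,K$, in any fixed order within a stage. Stage $s$ has a job $(s,e,a)$ for every edge $e$ and every map $a:e\to[N]$. The size of this job is
\begin{itemize}
\item a Bernoulli variable of mean $p_s:=\lambda_s/(|E|N^{d-1})$ on each machine $(v,a(v))$ with $v\in e$;
\item the constant $\delta_s:=1/(K\lambda_s|E|N^d)$ on the spare machine;
\item the constant $K$ on all other machines.
\end{itemize}
For fixed $K$ and $d$, the instance has polynomial size.

\begin{lemma}\label{lem:yes}
If there is a rainbow $K$-coloring, then $\optord\le2$.
\end{lemma}
\begin{proof}
For each $s$ and $e$, fix a vertex $v\in e$ of color $s$. Assign job $(s,e,a)$ to $(v,a(v))$ if that machine has load $0$, and to the spare machine otherwise. Cloud machines then have load at most $1$.

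A machine in a cloud of color $s$ is the first choice of at most $|E|N^{d-1}$ jobs, all from stage $s$. It therefore becomes loaded with probability at most $\lambda_s$. So the expected load of the spare machine is at most $\sum_s|E|N^d\lambda_s\delta_s=1$.
\end{proof}

\begin{lemma}\label{lem:no}
If every $K$-coloring has a monochromatic edge, then every policy that follows the order has makespan at least $K$ with probability at least $1/2$.
\end{lemma}
\begin{proof}
Along the run we keep, for each $v$, an integer $h_v$ and a set $A_v$ of machines of its cloud, all of load at least $h_v$. Initially $h_v=0$ and $A_v$ is the whole cloud. After stage $s$, let $U_s$ be the set of vertices $v$ for which at least $\gamma_{s+1}N$ machines of $A_v$ have load at least $h_v+1$. For $v\in U_s$, shrink $A_v$ to these machines and increase $h_v$ by one. Thus $|A_v|\ge\gamma_sN$ for all $v$ when stage $s$ starts.

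Call job $(s,e,a)$ \emph{critical} if, at the start of stage $s$, we have $(v,a(v))\in A_v$ for all $v\in e$. Each edge has at least $(\gamma_sN)^d$ critical jobs in stage $s$. Let $T_s:=(\gamma_sN)^d/(2d)$, so that
\[
p_sT_s=2K\gamma_{s+1}N\ge8dK|E|.
\]
For $v\in e$, call $(s,e,v)$ \emph{lucky} if at least $T_s$ critical jobs of $e$ in stage $s$ go to their Bernoulli machines in the cloud of $v$, and fewer than $p_sT_s/2$ of the first $\lceil T_s\rceil$ of these have size $1$. By Observation~\ref{obs:indep}, their successive sizes are independent Bernoulli variables. By a Chernoff bound, the triple is lucky with probability at most $\exp(-p_sT_s/8)\le\exp(-dK|E|)$. There are $dK|E|$ triples, so with probability at least $1/2$ none is lucky.

Suppose that none is lucky and that the makespan is less than $K$. Fix $s$ and $e$. No job is placed where its size is $K$. Fewer than half of the critical jobs of $e$ use the spare machine, because $\frac12(\gamma_sN)^d\delta_s=K$. So the cloud of some $v\in e$ receives at least $T_s$ of them, and at least $K\gamma_{s+1}N$ of these have size $1$. They land on at least $\gamma_{s+1}N$ distinct machines of $A_v$, so $v\in U_s$.

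Thus every $U_s$ meets every edge. If each vertex $v$ were missing from some $U_s$, we could give $v$ that color $s$, and no edge would be monochromatic. So some vertex $v$ lies in all $K$ sets. It ends with $h_v=K$ and $A_v\neq\emptyset$, contradicting the bound on the makespan.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
By Lemmas~\ref{lem:gl}, \ref{lem:yes} and~\ref{lem:no}, it is NP-hard to distinguish $\optord\le2$ from $\optord\ge K/2$. Take $K\ge8\alpha$.
\end{proof}

The hardness extends from values to policies. In the first case an $\alpha$-approximate policy has makespan at least $K$ with probability at most $1/4$. Simulating it distinguishes the two cases, so a polynomial-time such policy would imply $\mathrm{NP}\subseteq\mathrm{BPP}$.

\section{Algorithmic Results}\label{sec:alg}

We now prove Theorem~\ref{thm:alg}. The policy runs in \emph{phases}. A phase has a threshold $\tau$ and works on the set $J$ of jobs that are unassigned when it starts. Within a phase we divide all sizes by $\tau$, and with them $\opt$ and the $\mu_j$. Define
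\[
Y_{ij}:=\frac{\lfloor n\min(X_{ij},1)\rfloor}{n},\qquad
Z_{ij}:=X_{ij}\cdot\mathbf 1[X_{ij}>1],\qquad
z_{ij}:=\EE[Z_{ij}].
\]
Then
\begin{equation}\label{eq:split}
X_{ij}\le Y_{ij}+Z_{ij}+1/n.
\end{equation}

\paragraph{\underline{An LP Relaxation.}}
A \emph{level} is a number in $\{1,2,4,8,\dots\}$. For each level $\theta$, fix a rational approximation $b_{ij}(\theta)$ of the effective size, with
\[
\beta_\theta(Y_{ij})\le b_{ij}(\theta)\le\min\{1,\ \beta_\theta(Y_{ij})+1/n\}.
\]
For a vector $\vec\theta=(\theta_1,\dots,\theta_m)$ of levels, consider the following system in variables $x_{ij}\ge0$.
\begin{align*}
\textbf{LP-Load}(\vec\theta):\qquad
\sum_ix_{ij}&=1&&\text{for all }j\in J,\\
\sum_{j\in J}b_{ij}(\theta_i)\,x_{ij}&\le13&&\text{for all }i,\\
\sum_{i}\sum_{j\in J}z_{ij}\,x_{ij}&\le2.
\end{align*}

\begin{lemma}\label{lem:lp}
Let $\pi$ be a finitely supported distribution on levels with $\pi(\theta)\le2^{-4\theta}$ for all $\theta\ge2$. Draw $\theta_1,\dots,\theta_m$ independently from $\pi$. With probability at least $1-3\,\opt$, LP-Load$(\vec\theta\,')$ is feasible for every level vector $\vec\theta\,'\le\vec\theta$.
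\end{lemma}

\begin{proof}
Run an optimal policy for $J$, and stop it as soon as some load exceeds $1$. Let $\mathcal S$ be the event that this never happens. By Markov's inequality, $\Pr[\overline{\mathcal S}]\le\opt$. Let $I_{ij}$ indicate that the stopped run assigns $j$ to $i$, and let $L_i:=\sum_jI_{ij}Y_{ij}$. Then $L_i\le2$. Only the last job of the run can have $Z_{ij}>0$, and its size is at most the makespan. So by Observation~\ref{obs:indep},
\begin{equation}\label{eq:excess}
\EE\Big[\sum_{i,j}I_{ij}z_{ij}\Big]=\EE\Big[\sum_{i,j}I_{ij}Z_{ij}\Big]\le\opt.
\end{equation}

\emph{Step 1: one martingale for each machine and level.}
Call a martingale along the run \emph{$i$-local} if it changes only in steps that assign a job to $i$. In each step only one machine receives a job, and that machine is chosen before the size is seen. Hence a product of local martingales of distinct machines is a martingale.

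For $\theta\ge2$, define
\[
M_i^\theta:=\prod_{j\text{ assigned to }i\text{ so far}}2^{\theta\,(Y_{ij}-\beta_\theta(Y_{ij}))}.
\]
By Observation~\ref{obs:indep}, each new factor has conditional mean $1$. So $M_i^\theta$ is an $i$-local martingale. It starts at $1$ and lies in $(0,2^{2\theta}]$. For level $1$, define
\[
M_i^1:=\frac1{\pi(1)}\Big(1-\sum_{\theta\ge2}\pi(\theta)M_i^\theta\Big).
\]
This is also an $i$-local martingale starting at $1$. We have $\sum_{\theta\ge2}\pi(\theta)2^{2\theta}<1$ and $\pi(1)\ge1/2$, so $M_i^1\in[0,2]$. From now on these symbols denote the values at the end of the run.

\emph{Step 2: the true distribution is a mixture.}
For fixed $\vec\theta$, the product $\prod_iM_i^{\theta_i}$ is non-negative and has mean $1$. It is therefore the density of a probability measure $\Pr_{\vec\theta}$ on runs, with expectation $\EE_{\vec\theta}$. By construction $\sum_\theta\pi(\theta)M_i^\theta=1$ for each $i$. Since the levels are independent, the average of $\Pr_{\vec\theta}$ over $\vec\theta$ is the true distribution of the run.

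Apply Markov's inequality to $\Pr[\overline{\mathcal S}]\le\opt$ and to \eqref{eq:excess}. With probability at least $1-3\,\opt$, the vector $\vec\theta$ satisfies
\begin{equation}\label{eq:goodtheta}
\Pr\nolimits_{\vec\theta}[\mathcal S]\ge\frac12
\qquad\text{and}\qquad
\EE_{\vec\theta}\Big[\sum_{i,j}I_{ij}z_{ij}\Big]\le1.
\end{equation}

\emph{Step 3: effective loads.}
Fix $\vec\theta$ and $i$. Let
\[
S_i:=\sum_jI_{ij}\,\beta_{\theta_i}(Y_{ij}),\qquad M_{-i}:=\prod_{i'\ne i}M_{i'}^{\theta_{i'}},
\]
and note that $\EE[M_{-i}]=1$. We claim that $\EE_{\vec\theta}[S_i]\le6$.

If $\theta_i\ge2$, then
\[
\EE_{\vec\theta}\big[2^{\theta_i(S_i-L_i)}\big]=\EE_{\vec\theta}\big[1/M_i^{\theta_i}\big]=\EE[M_{-i}]=1.
\]
Jensen's inequality gives $\EE_{\vec\theta}[S_i]\le\EE_{\vec\theta}[L_i]\le2$.

If $\theta_i=1$, observe that $\sum_jI_{ij}(Y_{ij}-\EE[Y_{ij}])$ is the final value of an $i$-local martingale starting at $0$. Its product with $M_{-i}$ has mean $0$. Using $M_i^1\le2$ and $\beta_1(Y)\le\frac32\EE[Y]$, we get
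\[
\EE_{\vec\theta}[S_i]\le3\,\EE\Big[M_{-i}\sum_jI_{ij}\EE[Y_{ij}]\Big]=3\,\EE[M_{-i}L_i]\le6.
\]

\emph{Step 4: the solution.}
For $\vec\theta$ satisfying \eqref{eq:goodtheta}, set $x_{ij}:=\Pr_{\vec\theta}[I_{ij}=1\mid\mathcal S]$. On $\mathcal S$ every job is assigned, so $\sum_ix_{ij}=1$. Conditioning on $\mathcal S$ at most doubles the mean of a non-negative variable. Thus $\sum_{i,j}z_{ij}x_{ij}\le2$ and $\sum_j\beta_{\theta_i}(Y_{ij})x_{ij}\le12$. Finally, $b_{ij}(\theta_i')\le\beta_{\theta_i}(Y_{ij})+1/n$ whenever $\theta_i'\le\theta_i$. So $x$ is feasible for LP-Load$(\vec\theta\,')$.
\end{proof}

\subsection{The Algorithm}

Let $\ell:=\max\{\lceil\log m\rceil,\ell_0\}$, where $\ell_0$ is a sufficiently large absolute constant. Set
\[
B:=14,\qquad P:=\lceil10\log\ell\rceil,\qquad R:=4\ell(P+1),\qquad Q:=6B+\lceil20\log\ell\rceil .
\]
For each level $\theta$, set
\[
q_\theta:=\frac{2^{-8\theta}}{R},\qquad c_\theta:=8+\frac{\log R}{\theta},\qquad\text{so that}\quad 2^{-\theta c_\theta}=q_\theta.
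\]
A phase has $R$ rounds, grouped into \emph{passes} $0,1,\dots,P$ of $4\ell$ rounds each.

In round $r$ we solve LP-Load for the current levels and round it by Lemma~\ref{lem:st}, both deterministically. This gives an assignment $\sigma_r$ of \emph{all} of $J$, including the jobs assigned in earlier rounds. If $\sigma_r(j)=i$, the \emph{weight} of $j$ in this round is $w_r(j):=b_{ij}(\theta_i)$. We have
\begin{equation}\label{eq:round}
\sum_{j:\sigma_r(j)=i}w_r(j)\le B\ \text{ for all }i,\qquad\sum_jz_{\sigma_r(j),j}\le2.
\end{equation}

Some jobs $j$ are then \emph{offered} to their machines $\sigma_r(j)$. To \emph{try} $j$ on $i$ means the following. If $j$ is unassigned, we assign it to $i$ and observe $Y_{ij}$. If $j$ is already assigned, we draw a fresh sample from the distribution of $Y_{ij}$ and assign nothing. In both cases the value obtained is the \emph{outcome} of the trial.

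\begin{algorithm}[ht]
\caption{One phase}\label{alg:phase}
\begin{algorithmic}[1]
\State set $\theta_i\gets1$ and $D_i\gets0$ for every machine $i$
\State draw an independent uniform \emph{rank} $u_j\in\{1,\dots,\ell\}$ for every $j\in J$
\For{$r=1,\dots,R$}
  \If{some $\theta_i>\ell$, or LP-Load$(\vec\theta)$ is infeasible}
    \State \textbf{abort} the phase
  \EndIf
  \State compute $\sigma_r$, and select the offered jobs by the two rules below
  \For{each machine $i$}
    \For{each job $j$ offered to $i$, in order of index}
      \State try $j$ on $i$, and set $D_i\gets D_i+(\text{outcome})-w_r(j)$
      \If{$D_i>c_{\theta_i}$}
        \State machine $i$ \emph{overflows}; skip its remaining offers in this round
      \EndIf
    \EndFor
    \State \emph{flag} $i$ if it overflowed, and otherwise with probability $(q_{\theta_i}-p_{i,r})/(1-p_{i,r})$\label{line:flag}
    \If{$i$ is flagged}
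      \State $\theta_i\gets2\theta_i$ and $D_i\gets0$
    \EndIf
  \EndFor
\EndFor
\If{the unassigned jobs have $\sum_j\mu_j\le1$}
  \State assign them cheaply\label{line:finish}
\EndIf
\end{algorithmic}
\end{algorithm}

The number $p_{i,r}$ in Line~\ref{line:flag} is defined as follows. Take the list of all offers made to $i$ at its current level, through round $r$. Regard the list as fixed, and imagine trying it with independent outcomes, starting from $D_i=0$. Then $p_{i,r}$ is the probability of an overflow in round $r$, given none earlier. Outcomes are multiples of $1/n$, so a dynamic program over their partial sums computes $p_{i,r}$ in polynomial time.

It remains to specify the offers. Round $r$ is \emph{fine} for job $j$ if $w_r(j)\le1/\ell$, and \emph{coarse} otherwise. It is \emph{bad} for $j$ if machine $\sigma_r(j)$ is flagged in round $r$, and \emph{good} otherwise. A job offered in a good round is tried, so it is assigned by the end of that round.

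\paragraph{\underline{First Chance.}}
Job $j$ \emph{proposes} in a fine round if it has had exactly $u_j-1$ good fine rounds before. Such a proposal is always offered.

During pass $0$, job $j$ also proposes in a coarse round if it has had exactly $u_j-1$ good coarse rounds before. The coarse proposals to machine $i$ are offered if the coarse proposals that $i$ received in its earlier unflagged rounds have total weight at most $Q$. Otherwise they are refused. A job is \emph{rejected} if its coarse proposal is refused in a good round.

\paragraph{\underline{Second Chance.}}
This rule applies in passes $1,\dots,P$. A job is \emph{served} when this rule offers it in a good round. A rejected job is \emph{waiting} as long as it has not been served, has had fewer than $\ell$ bad rounds, and has had fewer than $\ell$ good fine rounds.

If round $r$ is coarse for $j$, the pair $(j,r)$ has \emph{type} $(i,k)$, where $i=\sigma_r(j)$ and $w_r(j)\in(2^{-k-1},2^{-k}]$. Let $N_{i,k}(r)$ be the number of pairs $(j,r')$ of type $(i,k)$ with $r'\le r$ in the current pass. In round $r$ we offer as many waiting jobs of type $(i,k)$ as possible, lowest indices first, subject to the quota
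\begin{equation}\label{eq:quota}
\#\{\text{offered now}\}+\#\{\text{served with type }(i,k)\text{ earlier in this pass}\}\le\lceil N_{i,k}(r)/\ell\rceil .
\end{equation}

Under both rules, the offers of a round depend only on the ranks and on the flags of earlier rounds. They ignore which jobs have actually been assigned. This is the purpose of the simulated trials.

\medskip
The guarantee for one phase, in the original units, is as follows.

\begin{theorem}\label{thm:phase}
For every $J$ and $\tau$, the largest load that Algorithm~\ref{alg:phase} adds to a machine has expectation $O(\tau\log\ell)$. If $\tau\ge24\,\opt$, the algorithm assigns all of $J$ with probability at least $3/4$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
For $t=0,1,\dots$, run a phase with threshold $\tau_t:=2^t\mu/m$ on the unassigned jobs, until none remain. Once $\tau_t\ge\mu$, replace the phase by the cheap assignment, which finishes and adds expected load at most $\tau_t$. There are $O(\log m)$ phases, each taking polynomial time.

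Let $t^*$ be the first index with $\tau_{t^*}\ge24\,\opt$. By \eqref{eq:mu} we have $\tau_0\le\opt$, so $\tau_{t^*}\le48\,\opt$. Unassigned jobs are independent of the past, so Theorem~\ref{thm:phase} applies to each phase conditionally on the earlier ones. In particular, phase $t^*+s$ is reached with probability at most $4^{-s}$. The expected makespan is at most
\[
O(\log\ell)\cdot\Big(\sum_{t<t^*}\tau_t+\sum_{s\ge0}4^{-s}\,2^s\,\tau_{t^*}\Big)=O(\log\log m)\cdot\opt.\qedhere
\]
\end{proof}

We prove Theorem~\ref{thm:phase} in the next four subsections, in units where $\tau=1$.

\subsection{Analysis: The Flags}

\begin{lemma}\label{lem:flags}
We always have $p_{i,r}\le q_{\theta_i}$, so Line~\ref{line:flag} is well defined. Conditioned on the ranks and on all flags before round $r$, the machines are flagged in round $r$ independently, machine $i$ with probability exactly $q_{\theta_i}$.
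\end{lemma}
\begin{proof}
Consider a fixed list of offers at level $\theta$. Each weight is at least the effective size $\beta_\theta$ of the corresponding outcome. So $2^{\theta D_i}$ is a non-negative supermartingale starting at $1$. By the maximal inequality, the list causes an overflow with probability at most $2^{-\theta c_\theta}=q_\theta$. Let $a\le a'\le q_\theta$ be the probabilities of an overflow before round $r$ and by the end of round $r$. Then
\[
p_{i,r}=\frac{a'-a}{1-a}\le a'\le q_\theta .
\]

By Observation~\ref{obs:indep}, every trial, real or simulated, has an outcome with its prior distribution given the past. So the joint law of ranks, outcomes and flags is unchanged if we draw in advance an independent outcome for each triple (machine, job, round), and an independent uniform variable for each use of Line~\ref{line:flag}.

Fix the ranks and a possible value $\varphi$ of the flags before round $r$. These determine the levels, assignments and offers through round $r$. The event that the flags equal $\varphi$ is an intersection $\bigcap_i\mathcal E_i$. Here $\mathcal E_i$ says that machine $i$, given these fixed offers, produces its own flags in $\varphi$. This event depends only on the outcomes and uniform variables of machine $i$. So the machines remain independent after conditioning.

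The only restriction that $\mathcal E_i$ places on the outcomes of the current level is that they caused no overflow before round $r$. Hence $i$ overflows in round $r$ with conditional probability $p_{i,r}$. Line~\ref{line:flag} raises the probability of a flag to exactly $q_{\theta_i}$.
\end{proof}

If the phase aborts, we continue, for the analysis only, to flag machines with probabilities $q_{\theta_i}$ and to double their levels until round $R$. Let $\Phi$ be the resulting $m\times R$ array of flags. The level of a machine is a function of its own earlier flags. So by Lemma~\ref{lem:flags}, the rows of $\Phi$ are independent and identically distributed, and \emph{$\Phi$ is independent of the ranks}. Moreover, $\Phi$ determines whether and when the phase aborts. It also determines every $\sigma_r$, and which rounds are fine, coarse, good or bad for each job.

\begin{lemma}\label{lem:abort}
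The phase aborts with probability at most $3\,\opt+2^{-3\ell}$. Each job has $\ell$ or more bad rounds with probability at most $2^{-8\ell}$.
\end{lemma}
\begin{proof}
To reach a level $\theta\ge2$, a machine must be flagged at level $\theta/2$. This has probability at most $Rq_{\theta/2}=2^{-4\theta}$. So the final levels satisfy the hypothesis of Lemma~\ref{lem:lp}. Levels only increase, so with probability at least $1-3\,\opt$ all the LPs are feasible. Some level exceeds $\ell$ with probability at most $m2^{-4\ell}\le2^{-3\ell}$.

Given the earlier flags, a round is bad for $j$ with probability at most $q_1$. So $j$ has $\ell$ or more bad rounds with probability at most $\binom R\ell q_1^\ell\le2^{-8\ell}$.
\end{proof}

In the next two subsections we condition on $\Phi$. The offers are then functions of the ranks, which remain independent and uniform.

\subsection{Analysis: First Chance}

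A job proposes in any given round with probability at most $1/\ell$. Over all its good rounds, it makes at most one fine proposal and at most one coarse proposal. Both are determined by its own rank.

\begin{lemma}\label{lem:firstload}
Let $F_i$ be the total weight of the first-chance offers to $i$ in rounds in which $i$ is not flagged. Then $\EE[\max_iF_i\mid\Phi]=O(\log\ell)$.
\end{lemma}
\begin{proof}
By the rule for coarse proposals and \eqref{eq:round}, coarse offers contribute at most $Q+B$.

Let $F_i'$ be the contribution of fine offers. It is a sum of independent terms in $[0,1/\ell]$, one for each job. By \eqref{eq:round}, its mean is at most $RB/\ell$. Jensen's inequality and \eqref{eq:mgf} give
\[
2^{\ell\,\EE[\max_iF_i'\mid\Phi]}\le\sum_i\EE\big[2^{\ell F_i'}\mid\Phi\big]\le m\,2^{\frac32RB}.
\]
So $\EE[\max_iF_i'\mid\Phi]\le1+\frac32RB/\ell=O(\log\ell)$.
\end{proof}

Define the \emph{conflict graph} $G$ on $J$ as follows. Distinct jobs $j,j'$ are adjacent if $\sigma_r(j)=\sigma_{r'}(j')$ for some round $r$ that is coarse for $j$ and some round $r'$ that is coarse for $j'$. This graph is determined by $\Phi$. By \eqref{eq:round}, each $\sigma_r$ gives a machine at most $B\ell$ jobs of weight above $1/\ell$. So the maximum degree of $G$ is at most $R^2B\ell$, which is at most $\ell^4$ for large $\ell_0$.

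\begin{lemma}\label{lem:reject}
Given $\Phi$, each job $j$ is rejected with probability at most $\ell^{-20}$. This event depends only on the ranks of $j$ and of its neighbors in $G$.
\end{lemma}
\begin{proof}
Fix $u_j$. This determines the good round $r$, if any, in which $j$ makes a coarse proposal, and the machine $i=\sigma_r(j)$. Job $j$ is rejected exactly when the coarse proposals to $i$ in earlier unflagged rounds have total weight above $Q$.

These proposals come from neighbors of $j$. Their total weight is a sum of independent $[0,1]$-valued terms, one for each neighbor. Pass $0$ has $4\ell$ rounds, so the mean is at most $4\ell\cdot B/\ell=4B$. By \eqref{eq:mgf} and Markov's inequality, the total exceeds $Q$ with probability at most $2^{6B-Q}\le\ell^{-20}$.
\end{proof}

\subsection{Analysis: Second Chance}

We first bound the weight that the second chance adds, and then show that it finishes.

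\begin{lemma}\label{lem:secondload}
In each pass, the jobs served on a machine have total weight at most $8B+2$.
\end{lemma}
\begin{proof}
Let $N_{i,k}$ be the last value of $N_{i,k}(r)$ in the pass. A pair of type $(i,k)$ has weight above $2^{-k-1}$, so \eqref{eq:round} gives $\sum_k2^{-k}N_{i,k}\le2\cdot4\ell B$. By \eqref{eq:quota}, the served weight is at most
\[
\sum_{k\ge0}2^{-k}\Big(\frac{N_{i,k}}{\ell}+1\Big)\le8B+2.\qedhere
\]
\end{proof}

A \emph{cluster} is a connected component of the subgraph of $G$ induced by the rejected jobs.

\begin{lemma}\label{lem:shatter}
Given $\Phi$, a job $j$ lies in a cluster of size at least $\ell^{10}$ with probability at most $4^{-\ell}$.
\end{lemma}
\begin{proof}
Suppose that $j$ lies in such a cluster $C$. We grow a set $T\subseteq C$ from $\{j\}$, measuring distances in $G$. A ball of radius $2$ has at most $\ell^8+1$ vertices. So while $|T|<\ell$, some vertex of $C$ is at distance more than $2$ from $T$. Since $C$ is connected, some vertex of $C$ is at distance exactly $3$ from $T$, and we add it.

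We obtain $\ell$ rejected jobs at pairwise distance at least $3$. They form a tree rooted at $j$, in which each child is at distance exactly $3$ from its parent. There are at most $4^\ell$ shapes of rooted trees on $\ell$ nodes, and at most $\ell^{12}$ choices for each child given its parent.

Jobs at pairwise distance at least $3$ have disjoint closed neighborhoods. By Lemma~\ref{lem:reject}, they are rejected independently. So the probability in question is at most $(4\ell^{12}\cdot\ell^{-20})^\ell\le4^{-\ell}$.
\end{proof}

\begin{lemma}\label{lem:clear}
If the phase does not abort, then no job in a cluster of size less than $\ell^{10}$ is waiting at the end.
\end{lemma}
\begin{proof}
Fix such a cluster $C$. Let $W_h$ be the set of its jobs that are waiting at the end of pass $h$. For $h\ge1$, let $S_h$ be the set of its jobs served in pass $h$. The sets $W_h$ and $S_h$ are disjoint subsets of $W_{h-1}$.

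Call a pair $(j,r)$ \emph{blocked} if $j\in W_h$ and $r$ is a good coarse round for $j$ in pass $h$. A job in $W_h$ has had fewer than $\ell$ bad rounds and fewer than $\ell$ good fine rounds. The pass has $4\ell$ rounds, so there are at least $2\ell|W_h|$ blocked pairs.

Consider a type $(i,k)$ that has a blocked pair, and let $(j,r)$ be one with $r$ largest. There are at most $N_{i,k}(r)$ blocked pairs of this type. Job $j$ was waiting in round $r$ and was not offered, so \eqref{eq:quota} held with equality. Machine $i$ was not flagged in that round, so all the jobs offered then were served. Hence at least $N_{i,k}(r)/\ell$ jobs were served with type $(i,k)$ in this pass. Each of them is rejected and adjacent to $j$, and so belongs to $S_h$.

A job is served at most once. Summing over types gives $2\ell|W_h|\le\ell|S_h|$. Therefore $|W_{h-1}|\ge|S_h|+|W_h|\ge3|W_h|$, and $|W_P|<\ell^{10}\,3^{-P}\le1$.
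\end{proof}

\subsection{Combining the Bounds}

\begin{lemma}\label{lem:left}
For each $j\in J$, the probability that the phase does not abort and $j$ is unassigned after round $R$ is at most $1/m$.
\end{lemma}
\begin{proof}
Suppose that the phase does not abort, that $j$ has fewer than $\ell$ bad rounds, and that $j$ is in no cluster of size at least $\ell^{10}$. We show that $j$ is offered in a good round, and hence is assigned.

If $j$ has at least $\ell$ good fine rounds, it is offered in the $u_j$-th of them. Otherwise it has at least $2\ell$ good coarse rounds in pass $0$, and proposes in the $u_j$-th of them. It is then either offered or rejected. If it is rejected, it can stop waiting only by being served, and it does stop by Lemma~\ref{lem:clear}.

By Lemmas~\ref{lem:abort} and~\ref{lem:shatter}, the probability in the statement is at most $2^{-8\ell}+4^{-\ell}\le2^{-\ell}\le1/m$.
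\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:phase}]
We bound the three parts of \eqref{eq:split} separately. The terms $1/n$ add at most $1$ to any machine. Line~\ref{line:finish} adds at most $1$ in expectation.

\emph{The parts $Y_{ij}$.}
Their total on machine $i$ is at most the sum of all outcomes on $i$, real and simulated. This sum equals the total weight tried on $i$, plus the last value of $D_i$ at each level. The machine tries jobs only at levels $\theta\le\ell$, and at level $\theta$ we always have $D_i\le c_\theta+1$. So these last values sum to at most
\[
\sum_{\text{levels }\theta\le\ell}\Big(9+\frac{\log R}{\theta}\Big)\le9(1+\log\ell)+2\log R=O(\log\ell).
\]
Machine $i$ is flagged in at most $1+\log\ell$ of the rounds that are carried out, and it is offered weight at most $B$ in each. In its other rounds it is offered total weight at most $F_i+(8B+2)P$, by Lemma~\ref{lem:secondload}. By Lemma~\ref{lem:firstload}, the maximum over machines of the sum of all these terms has expectation $O(\log\ell)$.

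\emph{The parts $Z_{ij}$.}
We bound their sum over all machines. By Observation~\ref{obs:indep}, its expectation is at most
\[
\EE\Big[\sum_r\sum_j\mathbf 1[j\text{ is offered in round }r]\cdot z_{\sigma_r(j),j}\Big].
\]
A job offered in round $r$ either proposes in that round or has been rejected. Given $\Phi$, this has probability at most $1/\ell+\ell^{-20}\le2/\ell$. By \eqref{eq:round}, the expectation is at most $4R/\ell=O(\log\ell)$. This proves the first claim.

\emph{Completion.}
Now let $\opt\le1/24$. By Lemma~\ref{lem:abort}, the phase aborts with probability at most $1/8+2^{-3\ell}\le1/6$. Let $\Lambda$ be the sum of $\mu_j$ over the jobs unassigned after round $R$, with $\Lambda:=0$ if the phase aborts. By Lemma~\ref{lem:left} and \eqref{eq:mu},
\[
\EE[\Lambda]\le\mu/m\le\opt\le1/24.
\]
So $\Pr[\Lambda>1]\le1/24$. With probability at least $1-1/6-1/24>3/4$, the phase reaches Line~\ref{line:finish} and assigns every job.
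\end{proof}

\section{Conclusions and Open Questions}

Efficient policies for unrelated machines are not limited by the adaptivity gap: the optimal adaptive policy can be approximated within $O(\log\log m)$. When the order of the jobs is prescribed, no constant factor is possible unless $\mathrm{NP}\subseteq\mathrm{BPP}$.

The main remaining question is whether a constant is achievable when the policy chooses the order. The best lower bound we know is the factor $3/2$ for deterministic sizes \cite{LST}. Our policy pays a constant at each of its $O(\log\log m)$ levels, so a constant ratio would need a different way of treating a machine that has been unlucky. It would also be interesting to determine the right ratio for a prescribed order.

Finally, Lemma~\ref{lem:lp} uses little about scheduling. It needs each step to consume fresh randomness on a single resource, and each resource to have bounded capacity. Similar random relaxations may be useful for other problems with a large adaptivity gap.

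\begin{thebibliography}{99}\small

\bibitem{Alon} N.~Alon. A parallel algorithmic version of the local lemma. \emph{Random Structures \& Algorithms}, 2(4), 1991.

\bibitem{ABKU} Y.~Azar, A.~Broder, A.~Karlin, and E.~Upfal. Balanced allocations. \emph{SIAM Journal on Computing}, 29(1), 1999.

\bibitem{ANR} Y.~Azar, J.~Naor, and R.~Rom. The competitiveness of on-line assignments. \emph{Journal of Algorithms}, 18(2), 1995.

\bibitem{Beck} J.~Beck. An algorithmic approach to the Lov\'asz local lemma. I. \emph{Random Structures \& Algorithms}, 2(4), 1991.

\bibitem{BDPSW} M.~Braverman, M.~Derakhshan, T.~Pollner, A.~Saberi, and D.~Wajc. New philosopher inequalities for online Bayesian matching, via pivotal sampling. In \emph{SODA}, 2025.

\bibitem{DGV} B.~Dean, M.~Goemans, and J.~Vondr\'ak. Approximating the stochastic knapsack problem: The benefit of adaptivity. \emph{Mathematics of Operations Research}, 33(4), 2008.

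\bibitem{EGMMZ} F.~Eberle, A.~Gupta, N.~Megow, B.~Moseley, and R.~Zhou. Configuration balancing for stochastic requests. In \emph{IPCO}, 2023.

\bibitem{EFGT} T.~Ezra, M.~Feldman, N.~Gravin, and Z.~G.~Tang. Online stochastic max-weight matching: Prophet inequality for vertex and edge arrival models. In \emph{EC}, 2020.

\bibitem{GKNS} A.~Gupta, A.~Kumar, V.~Nagarajan, and X.~Shen. Stochastic load balancing on unrelated machines. \emph{Mathematics of Operations Research}, 46(1), 2021.

\bibitem{GL} V.~Guruswami and E.~Lee. Strong inapproximability results on balanced rainbow-colorable hypergraphs. \emph{Combinatorica}, 38(3), 2018.

\bibitem{IS} S.~Ibrahimpur and C.~Swamy. Approximation algorithms for stochastic minimum-norm combinatorial optimization. In \emph{FOCS}, 2020.

\bibitem{Kelly} F.~Kelly. Notes on effective bandwidths. In \emph{Stochastic Networks: Theory and Applications}. Oxford University Press, 1996.

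\bibitem{KRT} J.~Kleinberg, Y.~Rabani, and \'E.~Tardos. Allocating bandwidth for bursty connections. \emph{SIAM Journal on Computing}, 30(1), 2000.

\bibitem{LLMV} S.~Lattanzi, T.~Lavastida, B.~Moseley, and S.~Vassilvitskii. Online scheduling via learned weights. In \emph{SODA}, 2020.

\bibitem{LST} J.~K.~Lenstra, D.~Shmoys, and \'E.~Tardos. Approximation algorithms for scheduling unrelated parallel machines. \emph{Mathematical Programming}, 46, 1990.

\bibitem{LX} S.~Li and J.~Xian. Online unrelated machine load balancing with predictions revisited. In \emph{ICML}, 2021.

\bibitem{MPUZ} B.~Moseley, K.~Pruhs, M.~Uetz, and R.~Zhou. Minimizing completion times of stochastic jobs on parallel machines is hard. arXiv:2601.17425, 2026.

\bibitem{PPSW} C.~Papadimitriou, T.~Pollner, A.~Saberi, and D.~Wajc. Online stochastic max-weight bipartite matching: Beyond prophet inequalities. In \emph{EC}, 2021. arXiv:2102.10261.

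\bibitem{SS} G.~Sagnol and D.~Schmidt genannt Waldschmidt. Restricted adaptivity in stochastic scheduling. In \emph{ESA}, 2021.

\bibitem{ST} D.~Shmoys and \'E.~Tardos. An approximation algorithm for the generalized assignment problem. \emph{Mathematical Programming}, 62, 1993.

\bibitem{TY} Y.~Teng and Z.~Yang. Computational hardness of online stochastic matching. arXiv:2611.23157, 2026.

\bibitem{TT} A.~Torrico and A.~Toriello. Dynamic relaxations for online bipartite matching. arXiv:1709.01557, 2017.

\end{thebibliography}

\end{document}
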